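# The local Langlands correspondence for disconnected groups without splitting hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaletha formulated a refined local Langlands conjecture for inner forms of quasi-split groups $G\rtimes A$, proved it when $G$ is a torus, and left all other disconnected groups open. We formulate the conjecture for every disconnected reductive group, using a canonical central extension of the centralizer of the parameter. Granting standard properties of $L$-packets of connected groups, we deduce it from Kaletha's conjecture for pure inner forms. We prove it unconditionally, with character identities, for all disconnected tori over all local fields, for discrete parameters of all real groups, and for all complex groups.

## 1. Introduction

Let $F$ be a local field and $\Gamma=\mathrm{Gal}(\bar F/F)$, with $\bar F$ a separable closure. Let $\tilde G$ be a smooth affine $F$-group with reductive identity component $G$, and let $Z$ be the centre of $G$. Components not defined over $F$ have no $F$-points, so we assume that $A=\tilde G/G$ is constant. Unless $G$ is a torus, $F$ has characteristic zero and parameters are tempered.

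### 1.1. Previous results

Say that $\tilde G$ is *of Kaletha type* if it is an inner form of $G^*\rtimes A$, where $G^*$ is quasi-split and $A$ preserves an $F$-pinning. Kaletha [K] stated a refined local Langlands conjecture for such groups. The results most relevant here are the following, all for groups of Kaletha type.

- Kaletha [K, §8] proved the conjecture when $G$ is a torus and $\operatorname{char}F=0$. Luo [Lu] described this correspondence intrinsically. Dillery [D] extended the underlying duality theorem to function fields.
- Kaletha and Mezo [KM] proved it for discrete parameters over $\mathbb R$.
- Fujii [F] constructed the parametrization for essentially unipotent supercuspidal representations.

Two classes are explicitly left open in [K, §1]: translation forms, and groups that are not pinned semidirect products even over $\bar F$. The second class contains the normalizer of a torus in $\mathrm{SL}_2$, and $\mathrm{SL}_2^{\pm}=\{g\in \mathrm{GL}_2:\det g=\pm1\}$. For non-split disconnected tori, [K, §8.3] and [D, §4] give a relative result, which takes a correspondence for one inner form as input.

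### 1.2. New results

Fix a pinning of $G$ over $\bar F$ and a nontrivial additive character of $F$. These play the role of a Whittaker datum.

For a parameter $\phi$ of $G$ put $\tilde S_\phi=\mathrm{Cent}(\phi,\hat G\rtimes A)$, and let $A^{[\phi]}$ be its image in $A$. For $x\in Z^1(\Gamma,G)$, let $\tilde G_x$ be the twist of $\tilde G$ and let $[x]$ be the Kottwitz character of $Z(\hat G)^\Gamma$. The group $A$ acts on $H^1(F,G)$ by $x_\sigma\mapsto\delta x_\sigma\sigma(\delta)^{-1}$, for $\delta\in\tilde G(\bar F)$. The stabilizer $A^{[x]}$ of the class of $x$ is the image of $\tilde G_x(F)$.

Let $\Pi_\phi(\tilde G_x)$ be the set of irreducible representations of $\tilde G_x(F)$ lying over $\Pi_\phi(G_x)$. Call $\delta$ *very regular* if it induces a strongly regular semisimple automorphism of $G_{\rm ad}$. Such elements are dense.

Kaletha's recipe, applied literally, fails for both classes above (§6). To correct it we construct in §4, with no further choices:

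- a central extension $1\to\mathbb C^\times\to\mathcal S_\phi\to\tilde S_\phi\to1$, with a normal subgroup $\mathcal S_\phi^\circ$ and a splitting $\iota$ over $Z(\hat G)^\Gamma$;
- for each $\mathbf s\in\mathcal S_\phi$ with semisimple image, a normalized endoscopic lift $\Phi_{\mathbf s}$, which is a function on the very regular elements of every $\tilde G_x(F)$.

The construction of $\mathcal S_\phi$ is purely cohomological. Let $\mathrm{Irr}(\mathcal S_\phi)$ be the set of irreducible representations on which $\mathbb C^\times$ acts tautologically and $\mathcal S_\phi^\circ$ acts trivially. Let $\mathcal S_\phi^{[x]}$ be the preimage of $A^{[x]}$. Define $\mathrm{Irr}(\mathcal S_\phi^{[x]},[x])$ in the same way, requiring also that $Z(\hat G)^\Gamma$ act through $\iota$ by $[x]$.

**Statement $\mathrm{LLC}(\tilde G,\phi)$.** *For every $x\in Z^1(\Gamma,G)$ there is an injection $\Pi_\phi(\tilde G_x)\to\mathrm{Irr}(\mathcal S_\phi^{[x]},[x])$, $\pi\mapsto\rho_\pi$, such that*
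$$e(G_x)\sum_{\pi}\operatorname{tr}\rho_\pi(\mathbf s)\,\Theta_\pi(\delta)=\sum_{c\in\tilde G_x(F)/G_x(F)}\Phi_{\mathbf s}(c\delta c^{-1})\tag{1}$$
*for all semisimple $\mathbf s\in\mathcal S^{[x]}_\phi$ and very regular $\delta\in\tilde G_x(F)$. It is bijective if $F\ne\mathbb R$ or $G$ is a torus.*

Here $e(G_x)$ is the Kottwitz sign. By linear independence of characters, (1) determines the injection.

**Theorem A.** *Let $\omega$ be an $A$-invariant character of $Z(F)$. There are a surjection of finite groups $A'\to A$, with $A'=A$ if $F$ is non-archimedean, and an $A'$-equivariant embedding of $Z$ in a torus $R$, such that:*

1. *the pushout of $\tilde G\times_AA'$ along $Z\to R$ is a pure inner form of a quasi-split group $G_R\rtimes A'$;*
2. *$R(F)\to(R/Z)(F)$ is surjective;*
3. *$\omega$ extends to an $A'$-invariant character of $R(F)$, which is unitary if $\omega$ is.*

**Theorem B.** *Assume properties (P1)–(P3) below.*

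1. *If $\tilde G$ is of Kaletha type, the case $x=1$ of $\mathrm{LLC}(\tilde G,\phi)$ is equivalent to Kaletha's conjecture for $\phi$ (statement (K) in §2.2), for any rigidification.*
2. *Kaletha's conjecture for pure inner forms implies $\mathrm{LLC}(\tilde G,\phi)$ for every $\tilde G$ and $\phi$. In particular, it implies his conjecture for all rigid inner forms.*

**Theorem C.** *$\mathrm{LLC}(\tilde G,\phi)$ holds unconditionally, for arbitrary $\tilde G$, in each of these cases:*

1. *$G$ is a torus, over any local field;*
2. *$F=\mathbb R$ and $\phi$ is discrete;*
3. *$F=\mathbb C$.*

*In these cases $\pi\mapsto\mathrm{Ind}\,\rho_\pi$ is a bijection*
$$\bigsqcup_{x\in A^{[\phi]}\backslash H^1(F,G)}\Pi_\phi(\tilde G_x)\longrightarrow\mathrm{Irr}(\mathcal S_\phi).\tag{2}$$

Case 1 contains the main theorem of [K] and removes its hypotheses on the extension, on its $F$-structure and on the characteristic. Case 2 extends the main theorem of [KM], which it uses, to all real groups. For non-abelian $G$ over $p$-adic fields, and for non-discrete real parameters, we obtain only the reduction in Theorem B.

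### 1.3. Properties of the connected correspondence

**(P1)** Packets of inequivalent parameters are disjoint. Automorphisms over $F$ permute packets as they permute parameters. Members of $\Pi_\phi$ have the central character $\omega_\phi$ of [B, §10.1].

**(P2)** Let $f:G_1\to G_2$ have central kernel and image containing the derived group. Then $\Pi_{\hat f\phi}$ consists of the constituents of the $\pi\circ f$ with $\pi\in\Pi_\phi$. For quasi-split groups, the stable characters satisfy $S\Theta_{\hat f\phi}=S\Theta_\phi\circ f$.

**(P3)** Twisting $\phi$ by a central cocycle multiplies $S\Theta_\phi$ by the corresponding character.

These are classical in the cases of Theorem C; see [L] and [B, §§9–11]. For the identity of stable characters, note that in those cases the sum of the members of a packet pulls back to the sum of the members of the packet for $G_{\rm sc}$.

## 2. Groups of Kaletha type

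In this section $G$ is quasi-split and $A$ acts on it, not necessarily faithfully, preserving an $F$-pinning. Let $z\in Z^1(u\to W,Z_0\to G)$ be a rigid cocycle [K1], where $Z_0\subset Z(G)^A$ is finite. It is *pure* if $Z_0=1$; in positive characteristic we use only pure cocycles.

Write $\tilde S^+_\phi$ for the preimage of $\tilde S_\phi$ in $\widehat{G/Z_0}\rtimes A$. Write $[z]$ for the character that $z$ defines on the preimage of $Z(\hat G)^\Gamma$. It is functorial, and trivial on the identity component.

### 2.1. Duality for tori

We use the same letter for a cocycle of $W_F$ in a dual torus and for its character. Let $f:T\to U$ be a map of tori killing $Z_0$. There is a bimultiplicative pairing, functorial in the complex $Z_0\to T\to U$, between

- cohomology classes of pairs $(z,t)$, with $t\in U(\bar F)$ and $f(z)=\partial t$, and
- pairs $(\psi,v)\in Z^1(W_F,\hat U)\times\widehat{T/Z_0}$ with $\hat f(\psi)=\partial\bar v$, modulo the pairs $(\partial w,\hat f(w))$ for $w\in\hat U$.

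Here $\bar v$ is the image of $v$ in $\hat T$. The pairing satisfies $\langle(1,t),(\psi,v)\rangle=\psi(t)$ and $\langle(z,t),(1,v)\rangle=[z](v)$. See [KS, §A.3], [K, §5.2] and [D, §3].

Let $G=T$ be a torus. For $\delta=t\rtimes a\in(T\rtimes A)_z(F)$ and $s=v\rtimes a^{-1}\in\tilde S_\phi^+$, use the complex $T\xrightarrow{1-a}T$ to define
$$\kappa(\delta,s)=\langle(z^{-1},t),(\phi^{-1},v)\rangle^{-1}.$$
For $t'$ and $v'$ lying over $1\in A$ we have
$$\kappa(t'\delta,v's)=\phi(t')\,[z](v')\,\kappa(\delta,s).\tag{3}$$
The next lemma is a form of the isomorphism of [K, §8.2]; compare [Lu].

**Lemma 1.** $\kappa(\delta_1\delta_2,s_2s_1)=\kappa(\delta_1,s_1)\,\kappa(\delta_2,s_2)$.

*Proof.* Write $\delta_1=t_1\rtimes a$, $\delta_2=t_2\rtimes b$, $s_1=v_1\rtimes a^{-1}$ and $s_2=v_2\rtimes b^{-1}$. Consider the class $(z^{-1},(t_1,t_2))$ for the complex $T\xrightarrow{(1-a,1-b)}T^2$. The two projections and the map $(t,t')\mapsto t\,a(t')$ carry it to the classes of $\delta_1$, $\delta_2$ and $\delta_1\delta_2$. The three dual classes pull back to
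$$((\phi^{-1},1),v_1),\qquad((1,\phi^{-1}),v_2),\qquad\big((\phi^{-1},a^{-1}(\phi)^{-1}),\,v_2\,b^{-1}(v_1)\big).$$
Since $\phi^{-1}a^{-1}(\phi)=\partial\bar v_1$, the product of the first two divided by the third is the coboundary of $(1,\bar v_1)$. ∎

### 2.2. Endoscopic lifts

Let $s\in\tilde S^+_\phi$ be semisimple, lying over $a^{-1}$. The pair $(\phi,s)$ gives an endoscopic group $H$, with $\hat H=\mathrm{Cent}(s,\hat G)^\circ$ and $\mathcal H=\hat H\phi(W_F)$. A $z$-pair $\xi^{\mathfrak z}:\mathcal H\to{}^LH^{\mathfrak z}$ gives a parameter $\phi^{\mathfrak z}$. For very regular $\delta\in(G\rtimes a)_z(F)$ put
$$\Phi_{\phi,s}(\delta)=\sum_\gamma\Delta_{KS}(\gamma^{\mathfrak z},\delta)\,\Delta_{IV}(\gamma,\delta)^{-2}\,S\Theta_{\phi^{\mathfrak z}}(\gamma^{\mathfrak z}).$$
The sum is over the stable classes of norms $\gamma\in H(F)$ of $\delta$, and $\gamma^{\mathfrak z}$ is any lift of $\gamma$. Extend $\Phi_{\phi,s}$ by zero to the other components.

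By the twisted Weyl integration formula, with compatible measures, this function is the transfer of $S\Theta_{\phi^{\mathfrak z}}$. For tori it equals $\kappa(\delta,s)$ by [K, §8.5]; in positive characteristic we take this as the definition. Kaletha's conjecture [K, §5.6] then reads as follows.

> **(K)** There is an injection $\Pi_\phi((G\rtimes A)_z)\to\mathrm{Irr}(\pi_0\tilde S_\phi^{+,[z]},[z])$, bijective if $F\neq\mathbb R$ or $G$ is a torus, for which (1) holds on $(G\rtimes A)_z(F)$ with $\Phi_{\phi,s}$ in place of $\Phi_{\mathbf s}$.

Here $\tilde S_\phi^{+,[z]}$ is the preimage of $A^{[z]}$. We omit his genericity clause, which concerns only $z=1$.

We recall the transfer factor from [K, §§4.9–4.11, 5.5]:
$$\Delta_{KS}=\epsilon\,\Delta_I^{-1}\Delta_{II}\Delta_{III}^{-1}\Delta_{IV}.$$
The terms $\Delta_I,\Delta_{II},\Delta_{IV}$ are computed in the simply connected and adjoint groups, and involve $s$ only through its image in $\hat G_{\rm ad}\rtimes A$. The term $\epsilon$ is the root number of $X^*(T)^a_{\mathbb C}-X^*(T_H)_{\mathbb C}$, where $T$ and $T_H$ are minimal Levi subgroups.

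For $\Delta_{III}$, conjugate $(z,\delta)$ to $(z^*,\delta^*\rtimes a)$ with values in an $a$-admissible maximal torus $S$, so that $\delta^*$ maps to $\gamma$ in the torus $S_a$ of coinvariants. Let $S^{\mathfrak z}$ be the centralizer of $\gamma^{\mathfrak z}$. Then, for the complex $S\xrightarrow{1-a}S\times_{S_a}S^{\mathfrak z}$,
$$\Delta_{III}=\big\langle\big((z^*)^{-1},(\delta^*,\gamma^{\mathfrak z})\big),\ (a_S^{-1},s_S)\big\rangle.\tag{4}$$
Here $s=s_S\rtimes a^{-1}$. The cocycle $a_S$ is the ratio of the inclusion $\mathcal H\subset{}^LG$ to $\xi^{\mathfrak z}$, each measured against the $L$-embedding of a maximal torus given by $\chi$-data.

**Lemma 2.** *The function $\Phi_{\phi,s}$ is independent of the $z$-pair and has the following properties.*

*(a) Let $p:G\to C$ be an $A$-equivariant map to a torus, injective on $Z_0$. Let $\eta\in Z^1(W_F,\hat C)$ and $v\rtimes a^{-1}\in\tilde S^+_\eta$. Then*
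$$\Phi_{\eta\phi,vs}(\delta)=\kappa(p(\delta),v\rtimes a^{-1})\,\Phi_{\phi,s}(\delta).$$

*(b) Let $f:G_1\to G_2$ be an $A$-equivariant surjection with central kernel, matching the pinnings and the cocycles $z$. Then $\Phi_{\hat f\phi,\hat fs}(\delta)=\Phi_{\phi,s}(f(\delta))$.*

*Proof.* For tori, (a) and (b) are bimultiplicativity and functoriality of the pairing. We treat the general case.

Two $z$-extensions are dominated by their fibre product. Passing to a larger $z$-extension changes nothing, by functoriality of (4) and (P2). Two choices of $\xi^{\mathfrak z}$ differ by a central cocycle $b$. This multiplies $a_S$ by $b^{-1}$, hence $\Delta_{KS}$ by $b(\gamma^{\mathfrak z})^{-1}$. By (P3) it multiplies the stable character by $b(\gamma^{\mathfrak z})$. This proves independence.

(a) Multiplication by $\eta$ identifies the groups $\mathcal H$ for $(\phi,s)$ and $(\eta\phi,vs)$. So we may use the same $H$, the same $z$-pair and the same $\phi^{\mathfrak z}$, and only $\Delta_{III}$ changes. Its second argument is multiplied by the pullback of $(\eta^{-1},v)$ from the complex $C\xrightarrow{1-a}C$. Its first argument maps to the class of $(p(z)^{-1},t)$, where $p(\delta)=t\rtimes a$. So $\Delta_{III}^{-1}$ is multiplied by $\kappa(p(\delta),v\rtimes a^{-1})$.

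(b) The map $\hat f:\hat H_2\to\hat H_1$ is dual to a central surjection $f_H:H_1\to H_2$. Take $H_1^{\mathfrak z}=H_1\times_{H_2}H_2^{\mathfrak z}$. Since $\mathcal H_1$ is the pushout of $\mathcal H_2$ along $\hat H_2\to\hat H_1$, the embedding $\xi_2^{\mathfrak z}$ induces an embedding $\xi_1^{\mathfrak z}$. The stable characters then match by (P2).

Over $\bar F$, the classes of norms of $\delta$ and of $f(\delta)$ are both indexed by the Weyl group cosets $W_H\backslash W_G^a$. Thus $f_H$ gives a $\Gamma$-equivariant bijection between them. A $\Gamma$-stable strongly regular class in a quasi-split group has a rational point [Ko1], so the two sums have the same index set.

The terms $\Delta_I,\Delta_{II},\Delta_{IV}$ agree. So do the terms $\epsilon$, because the contribution of the centre cancels in the virtual representation. The embeddings given by $\chi$-data are built from coroots and Tits lifts, so they commute with $\hat f$. Hence $f$ matches the first arguments of (4) and $\hat f$ matches the second. The terms $\Delta_{III}$ therefore agree by functoriality. ∎

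### 2.3. Three cases of (K)

**Proposition 3.** *Let $z$ be pure and $A=A^{[\phi]}$. Then (K) holds if $G$ is a torus, if $F=\mathbb R$ and $\phi$ is discrete, or if $F=\mathbb C$.*

*Proof.* The real case is the main result of [KM, §1.2].

*Tori.* We may assume $A=A^{[z]}$. For $s\in\tilde S_\phi$ choose a rational element $\delta_s$ whose image in $A$ is inverse to that of $s$. Put
$$\rho_\pi(s)=\kappa(\delta_s,s)\,\pi(\delta_s)^{-1}.$$
By (3) and Lemma 1, this is independent of $\delta_s$ and is a representation on which $\hat T^\Gamma$ acts by $[z]$. The formula can be solved for $\pi$, so $\pi\mapsto\rho_\pi$ is a bijection.

Compute the trace of $X\mapsto\delta X\delta_s^{-1}$ on the twisted group algebra $\bigoplus_\pi\mathrm{End}(\pi)$, using a basis of coset representatives. This gives
$$\sum_\pi\operatorname{tr}\pi(\delta_s^{-1})\operatorname{tr}\pi(\delta)=\sum_{c\,:\ c\delta c^{-1}\in T(F)\delta_s}\phi(c\delta c^{-1}\delta_s^{-1}).$$
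Multiplying by $\kappa(\delta_s,s)$ and using (3) gives (1).

*Complex groups.* Here $z=1$. Let $(T,B)$ belong to the pinning. Conjugate $\phi$ so that $\phi(re^{i\vartheta})=\exp(i\vartheta\mu+i\log r\cdot\nu)$, where $\mu,\nu\in X^*(T)_{\mathbb R}$ and $\mu+\varepsilon\nu$ is dominant for all small $\varepsilon>0$. This representative is unique. Hence $A$ fixes it and the corresponding character $\chi$ of $T(\mathbb C)$. The centralizer $S_\phi$ is a Levi subgroup of $\hat G$, so $\tilde S_\phi=S_\phi\rtimes A$ has component group $A$.

The packet of $G$ consists of $\mathrm{Ind}_B^G\chi$, which is irreducible [W]. So the packet of $G\rtimes A$ consists of the representations $\pi_\rho=\mathrm{Ind}_{B\rtimes A}^{G\rtimes A}(\chi\otimes\rho)$, for $\rho\in\mathrm{Irr}(A)$. A very regular element is conjugate to some $\delta=t\rtimes a$ with $t\in T$, and its fixed points on $G/B$ are indexed by $W_G^a$. The fixed point formula [AB, §5] gives $\Theta_{\pi_\rho}(\delta)=\operatorname{tr}\rho(a)\,\Psi(\delta)$, where
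$$\Psi(\delta)=D_G(\delta)^{-1}\sum_{w\in W_G^a}\chi(wt),\qquad D_G(\delta)=|\det(1-\mathrm{Ad}\,\delta;\mathfrak g/\mathfrak t)|_{\mathbb C}^{1/2}.$$

A semisimple $s\in S_\phi\rtimes a^{-1}$ preserves a Borel pair of $S_\phi$. After conjugating by $S_\phi$ we may therefore assume $s\in\hat T\rtimes a^{-1}$. Take $\mathcal H=\hat H\times W_{\mathbb C}={}^LH$ and trivial $\chi$-data. Then $a_S=1$ and $\Delta_{KS}=\Delta_{IV}=D_G/D_H$. The parameter $\phi$ lands in $\hat T^{a,\circ}$, so $\chi$ factors through $T_a=T_H$, and the stable character is $D_H(\gamma)^{-1}\sum_{w\in W_H}\chi(w\gamma)$.

Summing over $W_H\backslash W_G^a$ gives $\Phi_{\phi,s}=\Psi$ on $G\rtimes a$. Since $\Psi=\Theta_{\pi_1}$ is a class function, (1) follows from the orthogonality relations for $A$. ∎

## 3. Proof of Theorem A

Enlarging the centre so that condition 2 holds is the idea of Kaletha's $z$-embeddings [K2, §5]. The difficulty is to obtain conditions 1 and 3 at the same time.

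Write $M^\vee$ for the group of continuous characters $M\to\mathbb C^\times$. Put $S_E=\mathrm{Res}_{E/F}\mathbb G_m/\mathbb G_m$. For a torus $Q$, let $A$ act on $\mathrm{Map}(A,Q)$ by right translation. By Shapiro's lemma, restriction to $\Gamma$ followed by evaluation at $1$ is an isomorphism
$$H^2(A\times\Gamma,\mathrm{Map}(A,Q))\cong H^2(F,Q).\tag{5}$$
We also use the following elementary fact.

$(*)$ If $M/M_{\rm tors}$ is uniquely divisible, then $H^i(A,M_{\rm tors})\to H^i(A,M)$ is onto for $i\ge1$.

**Proposition 4.** *Let $C$ be a torus with an action of $A$. Let $\eta\in H^1(A\times\Gamma,C)$ and $\nu\in H^1(A,C(F)^\vee)$. There are a surjection $A'\to A$ as in Theorem A, and an $A'$-equivariant surjection $C'\to C$ whose kernel is a torus, such that $\eta$ lifts to $H^1(A'\times\Gamma,C')$ and $\nu$ vanishes in $H^1(A',C'(F)^\vee)$.*

*Proof.* Let $y\in H^1(F,C)$ be the restriction of $\eta$.

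*Step 1: $\nu$ is represented by characters of finite order.* Let $U\subset C(F)$ be the intersection of their kernels. It is open of finite index. By the existence theorem of local class field theory, applied over a splitting field of $C$, there is a finite Galois extension $E/F$ that splits $C$ and satisfies $N_{E/F}C(E)\subset U$.

Under the Tate–Nakayama isomorphism, $y$ is represented by some $\lambda\in X_*(C)$ with $N_{E/F}\lambda=0$. Define
$$q:Q=\mathrm{Res}_{E/F}C\times S_E\longrightarrow C,\qquad(c,e)\mapsto N_{E/F}(c\,\lambda(e)).$$
This map is onto on cocharacters, so its kernel $L$ is a torus. The element $1\in X_*(S_E)=\mathbb Z[\mathrm{Gal}(E/F)]/(N_{E/F})$ has norm zero and maps to $\lambda$. Hence $y$ lifts to $H^1(F,Q)$. Since $S_E(F)=E^\times/F^\times$, we have $q(Q(F))\subset U$. Put
$$C'=\{(c,f)\in C\times\mathrm{Map}(A,Q):\ q(f(a))=a(c)\text{ for all }a\in A\}.$$
This is an equivariant extension of $C$ by $\mathrm{Map}(A,L)$. Under (5), the obstruction to lifting $\eta$ to $C'$ becomes the obstruction to lifting $y$ to $Q$, which is zero. Also $C'(F)$ maps into $U$, so $\nu$ vanishes on $C'(F)$. We take $A'=A$.

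*Step 2: $F$ is non-archimedean.* The group $C(F)^\vee$ is the product of a torsion group and a complex torus. By $(*)$, Step 1 applies.

*Step 3: $F$ is archimedean.* Let $D=\mathbb Z[A]\otimes C$, and let $L$ be the kernel of the augmentation $D\to C$. The augmentation has a non-equivariant section over $F$. So $L$ is a torus and $y$ lifts to $D$. The $A$-module $D(F)^\vee$ is induced, so $\nu$ vanishes on $D(F)$.

If $F=\mathbb C$, put $D'=D$. If $F=\mathbb R$, let $L_0$ be the maximal anisotropic subtorus of $L$, and let $D'$ be the pushout of $D$ along $L_0\to\mathrm{Res}_{\mathbb C/\mathbb R}L_0$. In both cases $D\to C$ extends to $D'\to C$. The kernel $L'$ is an extension of a split torus by an induced torus, so $H^1(F,L')=0$.

For $F=\mathbb R$ the torus $D'/D$ is split. Thus in both cases $D'(F)/D(F)$ is an open subgroup of some $(\mathbb R^\times)^k$, with $k\ge0$. The pullback of $\nu$ to $D'(F)$ comes from $(D'(F)/D(F))^\vee$. By $(*)$ it is represented by characters of finite order.

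The obstruction to lifting $\eta$ to $D'$ lies in $H^2(A\times\Gamma,L')$ and vanishes on $\Gamma$. As $H^1(F,L')=0$, it is inflated from $H^2(A,L'(F))$. By $(*)$ it comes from a class in $H^2(A,M)$, for a finite submodule $M\subset L'(F)$. Let $A'$ be the extension of $A$ by $M$ defined by this class. The class vanishes on $A'$, so $\eta$ lifts to $H^1(A'\times\Gamma,D')$. Now apply Step 1 to $A'$ and $D'$. ∎

*Proof of Theorem A.* The group $\tilde G(\bar F)\rtimes\Gamma$ acts on the pinnings of $G_{\bar F}$. The stabilizer of our pinning is an extension of $A\times\Gamma$ by $Z(\bar F)$. Let $\xi\in H^2(A\times\Gamma,Z)$ be its class.

Choose a finite Galois extension $E/F$ that splits $Z$, kills $\xi|_\Gamma$, and kills the finite group $H^1(F,X^*(Z))$. Embed $Z$ in $P=(\mathrm{Res}_{E/F}\mathbb G_m)^n$. By Shapiro's lemma, $\xi|_\Gamma$ vanishes in $H^2(F,P)$.

The lattice $X^*(S_E)$ is the augmentation ideal of $\mathbb Z[\mathrm{Gal}(E/F)]$. A cocycle $m$ with values in $X^*(Z)$ defines an equivariant map $X^*(S_E)\to X^*(Z)$ by $\sigma-1\mapsto m_\sigma$. It carries the cocycle $\sigma\mapsto\sigma-1$ to $m$. Taking one such map for each cohomology class gives an embedding
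$$i:Z\to R_1=P\times S_E^k$$
that is surjective on $H^1(F,X^*(-))$. By local duality [M, I, §2], it is injective on $H^1(F,-)$. Since $S_E$ is anisotropic, $H^2(F,S_E)=0$, so $i$ kills $\xi|_\Gamma$.

Embed $Z$ equivariantly in $R_0=\mathrm{Map}(A,R_1)$ by $\zeta\mapsto(a\mapsto i(a\zeta))$, and put $C=R_0/Z$. This embedding is still injective on $H^1(F,-)$, so $R_0(F)/Z(F)=C(F)$. By (5) it kills $\xi$. Hence $\xi=\partial\eta$ for some $\eta\in H^1(A\times\Gamma,C)$.

Extend $\omega$ to a character $\chi_0$ of $R_0(F)$. Then $\nu_a=a(\chi_0)/\chi_0$ is a cocycle with values in $C(F)^\vee$. Apply Proposition 4 to $(\eta,\nu)$ and put $R=R_0\times_CC'$. This is a torus, $R/Z=C'$, and $R(F)\to C'(F)$ is onto. On $C'(F)$ we have $\nu_a=a(\psi)/\psi$ for some character $\psi$. So $\chi=\chi_0\psi^{-1}$ is an invariant extension of $\omega$. If $\omega$ is unitary, replace $\chi$ by $\chi/|\chi|$. This proves conditions 2 and 3.

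Since $\eta$ lifts to $C'$, the class $\xi$ vanishes in $H^2(A'\times\Gamma,R)$. Let $\tilde G_R$ be the pushout in condition 1. The stabilizer of the pinning in $\tilde G_R(\bar F)\rtimes\Gamma$ therefore has a continuous splitting $h$ over $A'\times\Gamma$.

The subgroup $h(A')$ makes $\tilde G_R(\bar F)$ a semidirect product. Conjugation by $h(\Gamma)$ fixes $h(A')$ and the pinning, so it defines a quasi-split group $G_R\rtimes A'$. Write $\sigma=z_\sigma h(\sigma)$ for $\sigma\in\Gamma$. Then $z\in Z^1(\Gamma,G_R)$ and $\tilde G_R=(G_R\rtimes A')_z$. ∎

## 4. The group $\mathcal S_\phi$ and the functions $\Phi_{\mathbf s}$

We define these objects using the preimage of $A^{[\phi]}$ in $\tilde G$, and extend $\Phi_{\mathbf s}$ by zero. So in this section we assume $A=A^{[\phi]}$.

### 4.1. Frames

Let $G^*$ be the quasi-split form of $G$ defined by the pinning. Suppose $Z\subset R$ with $C=R/Z$ a torus, and put $G_R=(G^*\times R)/Z$. There are exact sequences
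$$1\to G^*\to G_R\xrightarrow{\,p\,}C\to1,\qquad1\to\hat C\to\hat G_R\to\hat G\to1.$$

A *frame* consists of:

- a surjection of finite groups $A'\to A$ and an $A'$-equivariant embedding of $Z$ in a torus $R$;
- a cocycle $z\in Z^1(\Gamma,G_R)$ and an $F$-homomorphism $j:\tilde G\times_AA'\to(G_R\rtimes A')_z$ over $A'$, equal to the natural inclusion on $G(\bar F)$;
- a parameter $\phi_R$ of $G_R$ lifting $\phi$.

These data must satisfy two conditions.

**(F1)** $R(F)\to C(F)$ is onto.

**(F2)** $\Sigma=\mathrm{Cent}(\phi_R,\hat G_R\rtimes A')$ maps onto $\tilde S_\phi\times_AA'$.

For $x\in Z^1(\Gamma,G)$, the same map $j$ embeds $\tilde G_x\times_AA'$ in $(G_R\rtimes A')_{xz}$, and $p(xz)=p(z)$. The map $p\circ j$ is constant on components. It therefore gives a homomorphism
$$A'\to(C\rtimes A')_{p(z)}(F),\qquad a\mapsto c_a.$$
The image of $j$ is the preimage of $\{c_a:a\in A'\}$.

**Lemma 5.** *Frames exist.*

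*Proof.* For any torus $R\supset Z$, the parameter $\phi$ lifts to $G_R$ [La]. Projecting a lift to ${}^LR$ gives its central character on $R(F)$. By definition, $\omega_\phi$ is the restriction of this character to $Z(F)$. It depends only on the class of $\phi$ [B, §10.1], so it is $A$-invariant.

Apply Theorem A to $\omega_\phi$. This gives $A',R,z,j$ satisfying (F1), and an invariant extension $\chi$. Twisting a lift $\phi_R$ by $Z^1(W_F,\hat C)$ changes its central character by an arbitrary character of $C(F)=R(F)/Z(F)$. So we may assume that this central character is $\chi$. If $\phi$ is tempered then so is $\phi_R$, because $\chi$ is unitary and $\hat G_R\to\hat G\times\hat R$ has finite kernel.

Lift an element of $\tilde S_\phi\times_AA'$ to $s\in\hat G_R\rtimes A'$. Then $s\phi_Rs^{-1}=\eta\phi_R$ with $\eta\in Z^1(W_F,\hat C)$. Since $\chi$ is invariant, $\eta$ is trivial on $p(R(F))=C(F)$, so $\eta$ is a coboundary. Multiplying $s$ by an element of $\hat C$ therefore puts it in $\Sigma$. This proves (F2). ∎

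Suppose $\tilde G=(G^*\rtimes A)_z$ with $z$ rigid, and take for our pinning an $A$-stable $F$-pinning of $G^*$ defining the given Whittaker datum. We then call $(A,Z,z,\mathrm{id},\phi)$ the *tautological datum*, and put $\Sigma=\tilde S^+_\phi$ for it.

### 4.2. Comparing two frames

Consider two frames $(A_i,R_i,z_i,j_i,\phi_i)$ with groups $\Sigma_i$, for $i=1,2$. We allow one of them to be replaced by the tautological datum.

Put $A_{12}=A_1\times_AA_2$ and $R_{12}=R_1\times R_2$, with $Z$ embedded diagonally. Then $C_{12}=R_{12}/Z$ is a torus, and
$$G_{12}:=G_{R_{12}}=G_{R_1}\times_{G^*_{\rm ad}}G_{R_2}.$$
The images of $z_i$ and $j_i$ in the adjoint group are determined by $\tilde G$. So $z=(z_1,z_2)$ and $j=(j_1,j_2)$ are defined for $G_{12}$. They give a homomorphism $a\mapsto c_a$ on $A_{12}$ as before.

The maps dual to the two projections make $\phi_1$ and $\phi_2$ into parameters of $G_{12}$ lifting $\phi$. Hence $\phi_2=\eta\phi_1$ with $\eta\in Z^1(W_F,\hat C_{12})$.

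Let $s_i=g_i\rtimes a_i^{-1}\in\Sigma_i$ have the same image in $\tilde S_\phi$, and put $a=(a_1,a_2)$. In $\hat G_{12}$ we have $g_2=vg_1$ with $v\in\hat C_{12}$. Since $g_i\rtimes a^{-1}$ centralizes $\phi_i$, the element $v\rtimes a^{-1}$ centralizes $\eta$. Define
$$\beta(s_1,s_2)=\kappa(c_a,\,v\rtimes a^{-1}).$$
If the tautological datum occurs, its group $Z_0$ injects into $C_{12}$. We then use the duals of $G_{12}/Z_0$ and $C_{12}/Z_0$ to define $v$.

**Lemma 6.**

*(a) $\beta$ is a character of $\Sigma_1\times_{\tilde S_\phi}\Sigma_2$, trivial on the identity component.*

*(b) $\beta(s_1,s_2)\beta(s_2,s_3)=\beta(s_1,s_3)$ for any three frames. One of them may be replaced by the tautological datum.*

*(c) If $s_1,s_2$ lift an element of $Z(\hat G)^\Gamma$ and $a=1$, then $\beta(s_1,s_2)=[z_2](s_2)/[z_1](s_1)$.*

*(d) If the $s_i$ are semisimple and $\delta\in\tilde G_x(F)$ is very regular, lying over the image of $a$, then*
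$$\Phi_{\phi_2,s_2}(j_2(\delta,a_2))=\beta(s_1,s_2)\,\Phi_{\phi_1,s_1}(j_1(\delta,a_1)).$$

*Proof.* The maps $a\mapsto c_a$ and $(s_1,s_2)\mapsto v\rtimes a^{-1}$ are homomorphisms. So $\beta$ is a character by Lemma 1. For $a=1$, formula (3) gives $\beta=[p(z)](v)=[z](g_2g_1^{-1})$. This proves the rest of (a). It also proves (c), by functoriality of $[z]$.

For (b), form the triple product and its torus $C_{123}$. The first arguments of the three pairings are the images of one class under the maps $C_{123}\to C_{ij}$. The pullbacks of the second arguments satisfy $\eta_{13}=\eta_{12}\eta_{23}$ and $v_{13}=v_{12}v_{23}$. Now use functoriality and bimultiplicativity.

For (d), apply Lemma 2(b) to the two projections from $G_{12}$. This turns the two values into $\Phi_{\phi_i,\,g_i\rtimes a^{-1}}(j(\delta,a))$. Then apply Lemma 2(a). ∎

### 4.3. Definitions

Let $\mathcal S_\phi$ be the set of symbols $\lambda\langle s\rangle$, where $\lambda\in\mathbb C^\times$ and $s$ lies in the group $\Sigma$ of some frame, modulo the relations
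$$\langle s_2\rangle=\beta(s_1,s_2)\langle s_1\rangle.$$
By Lemma 6(b), each fibre of $\mathcal S_\phi\to\tilde S_\phi$ is a $\mathbb C^\times$-torsor. Multiply symbols belonging to the same frame by $\lambda\langle s\rangle\cdot\lambda'\langle s'\rangle=\lambda\lambda'\langle ss'\rangle$. By Lemma 6(a) this is well defined, and $\mathcal S_\phi$ is a central extension of $\tilde S_\phi$.

Using any frame, define
$$\mathcal S_\phi^\circ=\{\langle s\rangle:s\in\Sigma^\circ\},\qquad\iota(\zeta)=[z](\dot\zeta)^{-1}\langle\dot\zeta\rangle,\qquad\Phi_{\lambda\langle s\rangle}(\delta)=\lambda\,\Phi_{\phi_R,s}(j(\delta,a')).$$
In the second formula, $\dot\zeta\in Z(\hat G_R)^\Gamma$ is a lift of $\zeta$, which exists by (F2). In the third, $s$ lies over $a'^{-1}\in A'$, and the value is zero unless $\delta$ lies over the image of $a'$.

These three objects are independent of all choices, by Lemma 6(a), (c) and (d) respectively. For the first, note that the identity component of $\Sigma_1\times_{\tilde S_\phi}\Sigma_2$ maps onto each $\Sigma_i^\circ$. Thus $\Phi_{\mathbf s}$ is a Kottwitz–Shelstad lift, computed after an auxiliary enlargement of the centre on which it does not depend.

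For a fixed frame, let $K=\ker(\Sigma\to\tilde S_\phi)$ and $\theta(k)=\beta(1,k)$. Then $\langle k\rangle=\theta(k)$ for $k\in K$. So $\theta$ is a $\Sigma$-invariant character, and $\mathcal S_\phi$ is the pushout of $\Sigma$ along $\theta$. By (F2), $K$ is an extension of $N=\ker(A'\to A)$ by $\hat C^\Gamma$. By Lemma 6(c), $\theta=[z]$ on $\hat C^\Gamma$.

## 5. Proofs of Theorems B and C

By (P1) and Clifford theory, induction from the preimage of $A^{[\phi]}$ in $\tilde G_x(F)$ is a bijection on packets. Identity (1) for $\tilde G_x(F)$ is obtained by inducing both sides of the identity for that subgroup. So in proving $\mathrm{LLC}(\tilde G,\phi)$ and (2) we may assume $A=A^{[\phi]}$.

### 5.1. Proof of Theorem B(1)

For $s\in\tilde S^+_\phi$, choose $s_1$ in some frame with the same image in $\tilde S_\phi$, and put $\langle s\rangle=\beta(s_1,s)\langle s_1\rangle$. By Lemma 6(a) and (b), this is a well-defined homomorphism $\tilde S^+_\phi\to\mathcal S_\phi$ over $\tilde S_\phi$. It maps the identity component onto $\mathcal S^\circ_\phi$.

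By Lemma 6(c), $\langle s\rangle=[z](s)\,\iota(\zeta)$ whenever $s$ lifts $\zeta\in Z(\hat G)^\Gamma$. Hence pullback identifies $\mathrm{Irr}(\mathcal S_\phi^{[1]},[1])$ with $\mathrm{Irr}(\pi_0\tilde S_\phi^{+,[z]},[z])$. By Lemma 6(d), $\Phi_{\langle s\rangle}=\Phi_{\phi,s}$. So the two statements coincide. ∎

### 5.2. Proof of Theorem B(2)

Fix a frame and a cocycle $x$. We need (K) only for the pure inner form $(G_R\rtimes A')_{xz}$ and the parameter $\phi_R$. Put
$$\mathcal G=\tilde G_x(F),\qquad\mathcal G'=\mathcal G\times_AA',\qquad\mathcal G_R=(G_R\rtimes A')_{xz}(F).$$

*The group side.* If $g\in\mathcal G_R$ lies over $a$, then $p(g)c_a^{-1}\in C(F)$. By (F1), multiplying $g$ by an element of $R(F)$ puts it in the image of $j$. Thus
$$\mathcal G_R=R(F)\,j(\mathcal G'),\qquad R(F)\cap j(\mathcal G')=Z(F).$$
The central character $\chi$ of $\phi_R$ is $A'$-invariant by (F2). So restriction along $j$ identifies the representations of $\mathcal G_R$ on which $R(F)$ acts by $\chi$ with the representations of $\mathcal G'$ on which $Z(F)$ acts by $\omega_\phi$. Character functions correspond by restriction.

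By (P1) and (P2), this identifies the packet of $\phi_R$ with the packet of $\phi$ for $\mathcal G'$. Within it, $\Pi_\phi(\tilde G_x)$ is the set of members trivial on $N$.

*The dual side.* The image of $\mathcal G_R$ in $A'$ is the preimage of $A^{[x]}$. Let $\Sigma^{[x]}$ be its preimage in $\Sigma$. We have $[xz]=[x][z]$ by [Ko2, Lemma 1.4]. Hence $\mathrm{Irr}(\mathcal S^{[x]}_\phi,[x])$ is the set of $\rho\in\mathrm{Irr}(\pi_0\Sigma^{[x]},[xz])$ on which $K$ acts by $\theta$.

*Descent along $N$.* For semisimple $s\in\Sigma^{[x]}$ and very regular $\delta'\in\mathcal G'$, statement (K) gives
$$L(s,\delta'):=e(G_x)\sum_\pi\operatorname{tr}\rho_\pi(s)\,\Theta_\pi(\delta')=\sum_{c\in\mathcal G'/G_x(F)}\Phi_{\phi_R,s}(j(c\delta'c^{-1})).$$
Let $\delta\in\mathcal G$ be the image of $\delta'$. A term on the right equals $\Phi_{\langle s\rangle}(c\delta c^{-1})$ if $s$ and $c\delta'c^{-1}$ have inverse images in $A'$, and is zero otherwise. Consider the two averages
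$$\frac1{|N|}\sum_{n\in N}L(s,n\delta')\qquad\text{and}\qquad\frac1{|N|}\sum_{k\in K/\hat C^\Gamma}\theta(k)^{-1}L(sk,\delta').$$
For each $c$ such that $s$ and $c\delta c^{-1}$ have inverse images in $A$, exactly one $n$ and exactly one $k$ contribute. Also $\langle sk\rangle=\theta(k)\langle s\rangle$. So both averages equal
$$\sum_{c\in\mathcal G/G_x(F)}\Phi_{\langle s\rangle}(c\delta c^{-1}).$$

On the spectral side, the first average keeps exactly those $\pi$ that are trivial on $N$. The second keeps exactly those $\pi$ for which $K$ acts on $\rho_\pi$ by $\theta$, since the $\theta$-eigenspace is $\Sigma^{[x]}$-stable. Taking $s=1$ and using linear independence of characters shows that these two sets are equal.

Therefore $\pi\mapsto\rho_\pi$ restricts to an injection $\Pi_\phi(\tilde G_x)\to\mathrm{Irr}(\mathcal S^{[x]}_\phi,[x])$ satisfying (1). It is bijective whenever the map in (K) is. ∎

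### 5.3. Proof of Theorem C

If $G$ is a torus then so is $G_R$, and if $\phi$ is discrete then so is $\phi_R$. Thus Proposition 3 and §5.2 prove $\mathrm{LLC}(\tilde G,\phi)$ in all three cases. It remains to prove (2).

In these cases the refined correspondence for connected groups is a bijection
$$\bigsqcup_{z'\in H^1(F,G_R)}\Pi_{\phi_R}(G_{R,z'})\to\mathrm{Irr}(\pi_0S_{\phi_R}),\qquad\tau\mapsto\rho_\tau,$$
satisfying the character identities; for $F=\mathbb R$ see [K1, §5.6]. These identities determine it, so it is $A'$-equivariant by transport of structure.

Fix $z'$ and restrict the identity in (K) to $S_{\phi_R}\times G_{R,z'}(F)$. It becomes
$$\bigoplus_\pi\rho_\pi\boxtimes\pi\ \cong\ \bigoplus_{c\in A'^{[z']}}\ \bigoplus_{\tau\in\Pi_{\phi_R}(G_{R,z'})}\rho_\tau\boxtimes\tau^c.$$
So every $\rho_\pi$ lies over some $\rho_\tau$. Let $m$ be the order of the common stabilizer of $\tau$ and $\rho_\tau$ in $A'$. Comparing multiplicities gives $\sum_\pi[\rho_\pi:\rho_\tau][\pi:\tau]=m$. Frobenius reciprocity gives
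$$\sum_\pi[\pi:\tau]^2=m=\sum_{\rho\in\mathrm{Irr}(\pi_0\Sigma^{[z']})}[\rho:\rho_\tau]^2.$$
By Cauchy–Schwarz, $\sum_\pi[\rho_\pi:\rho_\tau]^2\ge m$. Since $\pi\mapsto\rho_\pi$ is injective, every $\rho$ lying over $\rho_\tau$ is some $\rho_\pi$. Clifford theory now shows that $\pi\mapsto\mathrm{Ind}\,\rho_\pi$ is a bijection from the union of the packets, over $z'\in A'\backslash H^1(F,G_R)$, onto $\mathrm{Irr}(\pi_0\Sigma)$.

The subset $\mathrm{Irr}(\mathcal S_\phi)$ consists of those representations on which $K$ acts by $\theta$. For these, $[z']=[z]$ on $\hat C^\Gamma$. This means that $p(z')$ is cohomologous to $p(z)$, so $z'$ is cohomologous to some $xz$. The map $H^1(F,G)\to H^1(F,G_R)$ given by $x\mapsto xz$ is $A'$-equivariant, and it is injective by (F1). Finally, by §5.2, $K$ acts on $\mathrm{Ind}\,\rho_\pi$ by $\theta$ exactly when $\pi\in\Pi_\phi(\tilde G_x)$. This proves (2). ∎

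## 6. The central extension is necessary

**A translation form.** Let $\operatorname{char}F\neq2$, and let $d\in F^\times$ be a non-square. Start with $(\mathbb G_m\rtimes\langle a\rangle)\times\langle b\rangle$, where $a$ and $b$ have order 2 and $a$ acts by inversion. Twist the Galois action by $\sigma(b)=(\sigma\sqrt d/\sqrt d)\,b$.

The rational points are generated by $F^\times$, $a$ and $\sqrt d\,b$. The commutator of the last two is $d^{-1}$. So the packet of the trivial character has four members. The packet of a quadratic character $\chi$ with $\chi(d)=-1$ has one member, of dimension two.

Both parameters take values in $\{\pm1\}\subset\hat T=\mathbb C^\times$. They therefore have the same centralizer in $\hat T\rtimes A$, and indeed in any extension of $A$ by $\hat T$. No recipe that uses only this centralizer and a fixed character $[z]$ can describe both packets.

**A non-split group.** Let $\tilde G=\mathrm{SL}_2^\pm$ over $\mathbb R$. Its centre over $\mathbb C$ is cyclic of order 4, so it is not of Kaletha type. For discrete $\phi$ we have $\tilde S_\phi=(\mathbb Z/2)^2$, which has four characters. The packet has a single member, which restricts to the sum of the holomorphic and antiholomorphic discrete series.

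Since $H^1(\mathbb R,\mathrm{SL}_2)=1$, the bijection (2) shows that $\mathcal S_\phi$ is the Heisenberg extension of $(\mathbb Z/2)^2$. In particular, $\mathcal S_\phi$ need not be pulled back from an extension of $A$.
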